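# Pinched Hyperbolization with Polynomial Volume

Claude

*Autonomous unpublished manuscript*

## Section 0. Introduction.

A simply connected closed manifold whose curvature is close to $+1$ is a sphere, whatever its size. In negative curvature size matters. Call a Riemannian manifold *$\epsilon$-pinched* if its sectional curvatures lie in $[-1-\epsilon,-1]$. By work of Gromov [G], a closed $\epsilon$-pinched manifold of dimension $n\ge4$ is diffeomorphic to a hyperbolic one once $\epsilon$ is small in terms of $n$ and the volume. The branched covers of Gromov and Thurston [GT] show that the volume cannot be omitted from this statement.

Ontaneda [O] went much further. By smoothing the strict hyperbolization of Charney and Davis [CD], he showed that every closed smooth manifold is the target of a degree one map from an $\epsilon$-pinched manifold, and that this map can be made to respect rational Pontryagin classes. Bustamante, Reyes and Riolo [BRR] have recently made the map stably tangential.

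These theorems do not bound the volume of the manifolds they produce, and their method of smoothing makes it at least exponential in $1/\epsilon$ (see 0.1). Chern–Weil theory only forces a power of $1/\epsilon$. We show that a power suffices.

**Main Theorem.** *For every $n\ge2$ there is $\alpha=\alpha(n)$ with the following property. Given a closed connected smooth manifold $M^n$, there is $C_M$ such that for every $\epsilon\in(0,1)$ there are a closed connected Riemannian manifold $N^n$ and a smooth map $f:N\to M$ satisfying:*

1. *$N$ is $\epsilon$-pinched.*
2. *$f_*:H_*(N;R)\to H_*(M;R)$ is onto for every coefficient ring $R$.*
3. *$N$ is $R$-orientable whenever $M$ is. In that case $f$ has degree one and is injective on $R$-cohomology.*
4. *The rational Pontryagin classes satisfy $p(N)=f^*p(M)$.*
5. $\operatorname{vol}(N)\le C_M\,\epsilon^{-\alpha}$.

Items 1–4 are Ontaneda's theorem. Item 5 is new, and our proof does not use [O]. A polynomial bound is the best possible kind of bound.

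**Addendum to Main Theorem.** *If $M$ is oriented and has a nonzero Pontryagin number, then every $N$ satisfying 1, 3 and 4 has volume at least $c(n)\,\epsilon^{-n/2}$.*

Let $V(M,\epsilon)$ be the infimum of the volumes of the manifolds satisfying 1–4.

**Corollary 1.** *If $M$ is oriented and has a nonzero Pontryagin number, then $\log V(M,\epsilon)$ is comparable to $\log(1/\epsilon)$ as $\epsilon\to0$.*

The examples of [GT] show that the pinching constant in Gromov's theorem tends to zero with the volume $v$, but their smoothing cannot give a rate better than $1/\log v$. We obtain a power.

**Corollary 2.** *For $n\ge4$ there is $c>0$ such that, for all large $v$, some closed $v^{-c}$-pinched $n$-manifold of volume at most $v$ is not homeomorphic to a hyperbolic manifold.*

**Proof.** Take $M=\mathbb{CP}^2\times T^{n-4}$. Then $p_1(N)\ne0$ rationally. Rational Pontryagin classes vanish for hyperbolic manifolds and are topological invariants by Novikov's theorem. ∎

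**Corollary 3.** *There are closed $\epsilon$-pinched $4$-manifolds with signature one and Euler characteristic $O(\epsilon^{-\alpha(4)})$.*

**Proof.** Take $M=\mathbb{CP}^2$ and apply the signature and Gauss–Bonnet theorems. ∎

For explicit inequalities in the opposite direction in dimension four, see [BKM].

**Remark.** The sharpest statement one could hope for is the Main Theorem with $\alpha=n/2$. We neither prove nor disprove it, and our exponent is very large. We also do not recover the refinement in [BRR]: we show only that $TN$ and $f^*TM$ agree stably up to a flat bundle.

We now describe the idea informally.

**0.1. The cost of a cone angle.** Let $n\ge3$. Near a singular face $Z$ of codimension two, the metrics of [GT] and [O] have the form
$$dr^2+\varrho(r)\sinh^2r\,d\theta^2+\cosh^2r\,g_Z,$$
where $\varrho$ moves from $1$ to a constant determined by the cone angle. One of the sectional curvatures is $-1-\frac12(\log\varrho)'\tanh r$. Changing the angle by a definite factor therefore takes a collar of width at least $c/\epsilon$, whose volume is exponential in $1/\epsilon$. To do better we need a hyperbolization whose singularities are small from the start.

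**0.2. Parallelepipeds.** We build $M$, up to homotopy, from Euclidean parallelepipeds that fit together almost flatly. They are dual to a fine arrangement of hypersurfaces, and their edges are the normals. For their faces to match, any two hypersurfaces must meet at a constant angle, so we use round spheres. Nearly tangent spheres would give large singularities. We show that near tangencies can be made sparse, and we remove them by lifting $M$ slightly into one more dimension.

**0.3. Pieces of every shape.** We replace each parallelepiped by an arithmetic hyperbolic manifold with corners that has the same angles and polynomial volume. The result lies almost totally geodesically in anti-de Sitter space, where it can be smoothed at unit scale.

The pieces generalize those of [CD]. The use of the spinor norm to control signs of intersections goes back to Millson and Raghunathan [MR], and we keep track of all components as is done for the special cycles of [KM]. Gromov–Thurston manifolds were placed in anti-de Sitter space in [MST].

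Section 1 constructs the arrangement and Section 2 its dual complex. Section 3 constructs the pieces, Section 4 smooths their union, and Section 5 completes the proof.

## Section 1. An Arrangement of Spheres.

Throughout, $C$, $c$ and the constants in $O(\cdot)$ depend only on $n$, while $C_M$ may depend on $M$. They can change from line to line. The construction has one parameter $s$, the reciprocal of a large integer. Every statement is made for $s$ sufficiently small in terms of $M$.

### 1.1. Centers and levels.

Embed $M$ in $\mathbb R^m$, $m=2n+1$, and dilate it by $s^{-2}$. Within distance $20$ of any of its points $x$, the manifold $M$ is then a graph over $T_xM$ of $C^1$-norm at most $s$. Fix a maximal $s$-separated subset of $M$, the *net*. It has at most $C_Ms^{-3n}$ points.

Choose finitely many *centers* in $s^2\mathbb Z^m$, within $O(s^2)$ of $M$, such that:

**(1.1.1)** *Each point of $M$ is within $1/20$ of a center. A ball of radius $10$ contains at most $C$ centers. Any $j+1\le n+1$ centers at mutual distances at most $7$ span a $j$-simplex of volume at least $c$.*

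To find them, take a maximal $1/40$-separated subset of $M$. Move its points one at a time, by less than $1/200$ within $M$, away from the boundedly many affine subspaces of dimension less than $n$ spanned by nearby points already placed. Then round.

For each center and each integer $l$ with $1\le ls\le9$, choose a *level* in $[ls,ls+s/2]\cap s^3\mathbb Z$, uniformly and independently at random. Index these choices by $i$, with center $o_i$ and level $t_i$, and put
$$\Sigma_i=\{w\in\mathbb R^m:|w-o_i|^2=t_i\}.$$

Let $I$ be a nonempty set of at most $n$ indices whose centers are distinct and at mutual distances at most $7$. The affine hull of these centers contains a unique point $o_I$ at which the numbers $t_i-|o_I-o_i|^2$ agree. Call their common value $r_I^2$. If it is positive we call $I$ a *tuple*. Then $\Sigma_I=\bigcap_{i\in I}\Sigma_i$ is a sphere of radius $r_I$ about $o_I$, and we put
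$$\omega_x(I)=\max_{w\in\Sigma_I}|w-x|.$$

### 1.2. Small spheres are sparse.

**Lemma 1.2.1.** *Let $\emptyset\ne D\subsetneq I$ and $\rho\ge s$. Fix the levels in $D$ so that $r_D\ge2\rho$. Then the probability that $0<r_I^2\le\rho^2$ is at most $C\rho^2/(s\,r_D)$.*

**Proof.** We have $r_I^2=r_D^2-|o_I-o_D|^2$. The vector $o_I-o_D$ is an affine function of the levels in $I\setminus D$, and this function is a bijection onto a linear subspace. Its inverse is $C$-Lipschitz, because $t_i-t_j=|o_I-o_i|^2-|o_I-o_j|^2$.

So wherever $0<r_I^2\le\rho^2$, some partial derivative of $r_I^2$ is at least $c\,r_D$ in absolute value. On a line in that coordinate direction $r_I^2$ is quadratic, so both conditions hold on at most two intervals of length $C\rho^2/r_D$. This bound exceeds the mesh $s^3$, and the lemma follows. ∎

**Lemma 1.2.2.** *There are $\kappa=\kappa(n)>0$ and a choice of levels with the following property, where $\delta=s^\kappa$. For every net point $x$ there is $\rho\in[s\delta^{-10},s^{1/2}]$ such that no tuple satisfies $\delta^3\rho\le\omega_x(I)\le\rho$.*

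**Proof.** Put $\theta_k=(10n)^{-k}$ and $L(k)=10n/\theta_k$. Every infinite sequence of sets of size at most $n$ has an infinite subsequence whose pairwise intersections are all equal [ER]. Sequences of a given length have only finitely many intersection patterns. By König's lemma there is therefore $J=J(n)$ such that every sequence of length $J$ has such a subsequence with indices $k_0<k_1<\dots<k_{L(k_0)}$.

Put $\kappa=\theta_J/10$ and $\rho_k=s^{1-\theta_k}$ for $1\le k\le J$. Then $\rho_k\in[s\delta^{-10},s^{1/2}]$ and $\rho_{k+1}\le\delta^4\rho_k$.

Suppose no $\rho_k$ works at $x$. Then there are tuples $I_k$ with $\delta^3\rho_k\le\omega_x(I_k)\le\rho_k$. Pass to a subsequence as above, with common intersection $D$. If $D\neq\emptyset$, then $\Sigma_D$ contains $\Sigma_{I_{k_0}}$ and $\Sigma_{I_{k_1}}$, so $r_D\ge\delta^3\rho_{k_0}/4$.

We bound the expected number of these configurations. At most $C\rho_k/s$ indices have a sphere that can meet $B(x,\rho_k)$, so there are at most $(C\rho_k/s)^n$ candidates for $I_k$. Condition on the levels in $D$. The events $0<r_{I_{k_l}}^2\le\rho_{k_l}^2$, for $l\ge1$, are then independent. By Lemma 1.2.1 each $l\ge1$ contributes a factor of at most
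$$\Big(\frac{C\rho_{k_l}}s\Big)^n\frac{C\rho_{k_l}^2}{s\,\delta^3\rho_{k_0}}
\le C s^{\theta_{k_0}-(n+2)\theta_{k_l}-3\kappa}\le s^{\theta_{k_0}/2}.$$
If $D=\emptyset$, the same bound follows by conditioning on one level in each tuple, since single spheres have radius at least $1$.

There are at most $s^{-1}$ candidates for $I_{k_0}$. So the expected number of configurations at $x$ is at most $Cs^{5n-1}$. Summing over the net gives at most $C_Ms^{2n-1}<1$. ∎

We fix such levels, and keep the notation $\delta=s^\kappa$.

### 1.3. Removing the small spheres.

For a positive function $b$ on $M$ put
$$h_i(x)=|x-o_i|^2+b(x)^2-t_i,\qquad S_i=\{h_i=0\}\subset M,\qquad S_I=\bigcap_{i\in I}S_i .$$
If $x\in S_I$ and $1\le|I|\le n$, then $I$ is a tuple and $r_I^2=|x-o_I|^2+b(x)^2$.

**Proposition 1.3.1.** *There is a smooth $b:M\to[s/\delta,s^{1/3}]$ with $|\nabla b|\le1$ such that:*

(a) *no $n+1$ of the $S_i$ meet;*

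(b) *if $x\in S_I$, then $r_I\ge b(x)/\delta$;*

(c) *the components of $M\setminus\bigcup S_i$ have diameter at most $8s$.*

**Proof.** Start with the constant function $b_*=s/\delta$ on $\mathbb R^m$. Suppose there are an unused tuple $I$ and a point $x\in M$ with
$$|x-o_I|\le r_I\le2b_*(x)/\delta .$$
Replace $b_*$ by $\max(b_*,\,3r_I-|\cdot-o_I|)$ and call $I$ used. Repeat until no such tuple remains. The resulting function is $1$-Lipschitz.

We claim that used tuples have $r_I\le s^{1/2}$. When $I$ is used, there are two possibilities. Either $b_*(x)=s/\delta$, and we call $I$ a root. Or some earlier tuple $I'$, its parent, has $3r_{I'}-|x-o_{I'}|\ge\delta r_I/2$. In the second case $r_I\le6r_{I'}/\delta$ and $|o_I-o_{I'}|\le r_I+3r_{I'}$. Hence
$$\omega_y(I)\le16\,\delta^{-1}\omega_y(I')\quad\text{for every }y.$$
A root has $\omega_y\le5s\delta^{-2}$ for some net point $y$. This is below the gap that Lemma 1.2.2 provides at $y$, and the descendants of the root cannot jump that gap. The claim follows, and so $b_*\le3s^{1/2}$.

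Mollify to obtain a smooth $b$ with $b_*\le b\le\frac32b_*$ and $|\nabla b|\le1$. By (1.1.1), the differences of $n+1$ functions $h_i$ with distinct centers have independent gradients on $M$ in the relevant region. They vanish simultaneously at only finitely many points there. Adding a small generic constant to $b^2$ therefore gives (a), while keeping $b\le2b_*$.

Let $x\in S_I$. Then $|x-o_I|\le r_I$ and $b(x)\le r_I$. If $I$ had been used we would have $b(x)\ge2r_I$. So $I$ is unused, and $r_I>2b_*(x)/\delta$. This gives (b).

Finally, let $x,x'\in M$ with $|x-x'|=4s$. Take a center $o$ within $1/10$ of $x-2(x'-x)/|x'-x|$. The function $|\cdot-o|^2+b^2$ increases by at least $8s$ from $x$ to $x'$, with values in $[3,5]$. Consecutive levels differ by at most $3s/2$, so some $h_i$ changes sign. This gives (c). ∎

## Section 2. The Dual Cube Complex.

### 2.1. The space of spheres.

Let $\mathbb E$ be the space of functions $\varphi(w)=\lambda|w|^2+(\text{affine function})$ on $\mathbb R^m$. The quadratic form
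$$(\varphi,\varphi)=|\tfrac12\nabla\varphi(x)|^2-\lambda\varphi(x)$$
does not depend on $x$ and has signature $(m+1,1)$. Put $e_i(w)=|w-o_i|^2-t_i$, and let $E_I$ be the span of the $e_i$ with $i\in I$. We have
$$g_{ij}:=(e_i,e_j)=\tfrac12(t_i+t_j-|o_i-o_j|^2)\in\tfrac12s^4\mathbb Z .$$

For $x\in M$ and $b=b(x)$, the function $\tau_x(w)=(|w-x|^2+b^2)/b$ is a unit timelike vector. Reversing the sign of the form on $\tau_x$ gives the Euclidean norm
$$\|\varphi\|_x^2=|\tfrac12\nabla\varphi(x)|^2+\tfrac12\big(\lambda^2b^2+\varphi(x)^2/b^2\big).$$
Let $T_x\subset\mathbb E$ consist of the functions $2\langle v,\cdot-x\rangle$ with $v\in T_xM$. We identify $T_x$ with $T_xM$. The orthogonal projection $\operatorname{pr}_x:\mathbb E\to T_x$ sends $\varphi$ to the tangential part of $\frac12\nabla\varphi(x)$.

**Lemma 2.1.1.** *Let $x,y\in M$ with $|x-y|\le10s$. In (b)–(d) assume that $y\in S_I$.*

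(a) *The norm $\|\cdot\|_x$, the vector $\tau_x$ and the plane $T_x$ are $O(\delta)$-close to those at $y$.*

(b) *$E_I\perp\tau_y$, and $\|\sum_{i\in I}\mu_ie_i\|_y\ge c\,b(y)\,\delta^{-1}|\mu|$.*

(c) *Every vector of $E_I$ makes an angle $O(\delta)$ with $T_x$.*

(d) *Use projection to $T_xM$ as coordinates, and put $n_i=\operatorname{pr}_xe_i$. For $i\in I$ we have $\frac12\nabla h_i=n_i+O(b(y))$ on the ball of radius $10s$ about $x$.*

**Proof.** We have $|x-y|\le10\delta b(y)$. Moving from $y$ to $x$ therefore changes the coordinates $(\frac12\nabla\varphi,\lambda b,\varphi/b)$ by a linear map $1+O(\delta)$. This gives (a).

Next, $(e_i,\tau_y)=-h_i(y)/2b(y)=0$. Since $y-o_I$ is orthogonal to the affine hull of the centers,
$$\Big\|\sum\mu_ie_i\Big\|_y^2=\Big|\sum\mu_i(y-o_i)\Big|^2+b(y)^2\Big(\sum\mu_i\Big)^2
=r_I^2\Big(\sum\mu_i\Big)^2+\Big|\sum\mu_i(o_I-o_i)\Big|^2 .$$
By (1.1.1) this is at least $c\,r_I^2|\mu|^2$. So (b) follows from Proposition 1.3.1(b).

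The vector $y-o_i$ is tangent to $M$ up to $O(s)$. Hence $\|e_i-\operatorname{pr}_ye_i\|_y=O(b(y))$, and (c) follows from (a) and (b). Part (d) follows by differentiating $h_i$ and using $|\nabla b|\le1$. ∎

In particular the $S_i$ are smooth hypersurfaces with normal crossings.

### 2.2. Faces and fans.

A *face of type $I$* is the closure of a component of $S_I\setminus\bigcup_{j\notin I}S_j$. Here $S_\emptyset=M$, and faces of type $\emptyset$ are called *regions*. Faces are compact connected manifolds with corners, of diameter at most $8s$.

Let $P$ be a region, and choose signs $\varepsilon_i$ with $\varepsilon_ih_i\le0$ on $P$. The *cone* of a face $G\subset P$ of type $I$ is the cone spanned by the vectors $\varepsilon_ie_i$, $i\in I$.

**Lemma 2.2.1.** *Every face is contractible. For $x\in P$, the map $\operatorname{pr}_x$ carries the cones of the faces of $P$ onto a complete simplicial fan in $T_x$, with distinct faces giving distinct cones. There are at most $C$ such cones.*

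**Proof.** At most $C$ hypersurfaces meet $P$. Work in the coordinates of Lemma 2.1.1(d). Let $y$ lie in a face of $P$ of type $I$. By Lemma 2.1.1, for every $t\in[0,1]$ the vectors
$$(1-t)n_i+\tfrac t2\nabla h_i(y),\qquad i\in I,\tag{2.2.2}$$
are independent, and their span is within angle $O(\delta)$ of the span of the $n_i$.

Choose a unit vector $d$ at distance at least $c$ from $\operatorname{span}(n_i:i\in I)$ for each of the boundedly many types with $|I|<n$. Then the linear function $\langle d,\cdot\rangle$ has no critical point on any stratum of $P$ of positive dimension. At a vertex $y$, the coefficients of $d$ in the bases (2.2.2) never vanish, so their signs do not depend on $t$.

Consider the superlevel sets of this function on a face $G$. Passing a vertex that is a local maximum adds a point. Passing any other vertex does not change the homotopy type, because the part of an orthant on which the function increases is then nonempty and convex. So $G$ is homotopy equivalent to its set of local maxima. Since $G$ is connected, it is contractible and has exactly one local maximum. For $G=P$ this says that $d$ lies in exactly one of the projected vertex cones, and in its interior.

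Each edge of $P$ is an arc, and the outward normals at its two ends point in opposite directions along it. By the homotopy (2.2.2), the projected cones of the two ends lie on opposite sides of the projected cone of the edge. So the number of vertex cones containing a generic vector does not change across walls. It is therefore equal to one.

Apply the same wall-crossing argument to a face $G$, modulo the span of its normals. It shows that the vertex cones of $G$ cover a neighborhood of the open cone of $G$. Suppose the open cones of $G$ and $G'$ meet. A generic vector near a common point then lies in a vertex cone of $G$ and in one of $G'$, so $G$ and $G'$ share a vertex. Their cones are faces of one simplicial cone, and hence $G=G'$. Thus the cones form a complete fan, and their number is bounded by the number of types. ∎

### 2.3. The complex $K$.

Let $K$ have one cube $[0,1]^I$ for each face $G$ of type $I$. Its facet $x_i=0$ is the cube of the face of type $I\setminus\{i\}$ adjacent to $G$ on the side $h_i<0$. Its facet $x_i=1$ corresponds to the side $h_i>0$. We write $I(\sigma)$ for the type of a cube $\sigma$, and $y(\sigma)\in M$ for the vertex dual to an $n$-cube $\sigma$.

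By Lemma 2.2.1, $K$ is a closed PL $n$-manifold with at most $C_0=C_0(n)$ $n$-cubes at each vertex. It has at most $C_Ms^{-3n}$ $n$-cubes. Indeed, a ball of radius $s$ meets boundedly many hypersurfaces, and by Lemma 2.1.1(b), (d) it contains at most one vertex of each type.

Since faces are contractible, there is a map $\psi:K\to M$ sending the barycentric simplex of each chain $G_0\subset\dots\subset G_k$ into $G_k$. It sends the contractible cell dual to each cube into the corresponding face. By induction over the faces, **$\psi$ is a homotopy equivalence**. It maps each $n$-cube $\sigma$ to within $8s$ of $y(\sigma)$.

Let $\sigma_0$ be a cube, and put $E_0=E_{I(\sigma_0)}$. For $\sigma\supset\sigma_0$, take the cone in $E_0^\perp$ spanned by the orthogonal projections of the vectors $\pm e_i$, $i\in I(\sigma)\setminus I(\sigma_0)$. The sign is $+$ exactly when $x_i=0$ on $\sigma_0$. Let $\operatorname{Fan}(\sigma_0)$ be the union of these cones.

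The set $E_0\oplus\operatorname{Fan}(\sigma_0)$ is a tangent cone of the fan of a region. So Lemmas 2.1.1 and 2.2.1 give:

**(2.3.1)** *The cones of $\operatorname{Fan}(\sigma_0)$ have disjoint relative interiors. For every $n$-cube $\sigma\supset\sigma_0$, the set $E_0\oplus\operatorname{Fan}(\sigma_0)$ is the graph of an $O(\delta)$-Lipschitz map over $E_{I(\sigma)}$, in the norm $\|\cdot\|_{y(\sigma)}$.*

## Section 3. Hyperbolization Pieces with Prescribed Angles.

Let $I$ be the type of a cube, possibly empty, and put $G=2s^{-4}(g_{ij})_{i,j\in I}$. This is a positive definite integer matrix with entries $O(s^{-4})$. By Lemma 2.1.1(b), $\|G^{-1}\|\le1$. Fix a power $\ell$ of $3$, large in terms of $n$ only.

### 3.1. Marked lattices.

The ring $\mathcal O=\mathbb Z[\sqrt3]$ is a principal ideal domain, and all its units have norm $+1$. Write $x^*$ for the Galois conjugate of $x$. A *split lattice* is a quadratic $\mathcal O$-module $(U,Q)$ isomorphic to $(\mathcal O^{2r},\sum x_jy_j)$. Its bilinear form is normalized by $\langle u,u\rangle=2Q(u)$.

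We use two standard facts.

- A unimodular quadratic lattice with a totally isotropic subspace of half the dimension is split, and $O(U)$ is transitive on its Lagrangian direct summands. To see this, complete a basis of such a summand to a hyperbolic basis.
- The spinor norm of an element of $O(U)$ is a unit times a square. This holds for nonsingular quadratic modules over any principal ideal domain [B].

A *marked lattice of type $I$* is a split lattice of rank $2r$, $r=|I|+1$, together with vectors $u_0$ and $u_i$ ($i\in I$). We require that they be linearly independent modulo $\sqrt3$ and satisfy
$$Q(u_0)=\ell\sqrt3,\qquad\langle u_0,u_i\rangle=0,\qquad\langle u_i,u_j\rangle=-2\ell G_{ij}.$$
Their orthogonal complement $V\subset U\otimes\mathbb R$ has signature $(|I|,1)$, and its Galois conjugate is positive definite. In particular $V\cap U$ contains no nonzero isotropic vector.

*The positive sheet.* Let $p\in V$ with $\langle p,p\rangle=-1$. Pair a basis of a Lagrangian summand with the vectors $(p,u_i)_{i\in I}$ and with the vectors $(u_0,u_i)_{i\in I}$. Call the resulting determinants $D_1$ and $D_2$. The first family spans a maximal negative definite subspace, and the second does so after conjugation. Hence $D_1D_2^*\ne0$.

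The sign of $D_1D_2^*$ does not depend on the basis, because units have norm $+1$. Nor does it depend on the Lagrangian. Indeed, an element of $O(U)$ reverses the orientation of maximal negative subspaces at a real place exactly when its spinor norm is negative there, and a unit has the same sign at both places. The sign changes when $p$ is replaced by $-p$. We call the sheet of the hyperboloid on which it is $+$ the *positive sheet*.

*Orientation.* Modulo $\sqrt3$, the marked vectors form a basis of a Lagrangian. If the $\bar z_j$ are dual to them, then $\bigwedge_j(\bar u_j\wedge\bar z_j)$ is independent of choices. It is the reduction of exactly one of the two generators of $\Lambda^{2r}U$ with Gram determinant $(-1)^r$. This orients $U\otimes\mathbb R$. An ordering of $I$ then orients $V$ and its positive sheet, and reordering acts by the sign of the permutation.

Let $Y_I$ be the set of isomorphism classes of marked lattices of type $I$ together with a point of the positive sheet.

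**Lemma 3.1.1.** *$Y_I$ is a closed hyperbolic manifold of dimension $|I|$, possibly disconnected. It has no essential loop of length at most $100$, and its volume is at most $s^{-C}$. The space $Y_\emptyset$ is a single point.*

**Proof.** Let $\gamma$ be an automorphism of a marked lattice. Modulo $\ell$, the marked vectors span a Lagrangian summand. The map $\gamma$ is the identity on this summand, and hence on the quotient. So $\operatorname{tr}\gamma-2r\in\ell\mathcal O$. The conjugate of this number has absolute value at most $4r$.

If $\gamma$ moves some point by at most $100$, the number itself has absolute value at most $4re^{100}$. For large $\ell$ it must then vanish. The conjugate of $\gamma|_V$ is thus orthogonal with maximal trace, so $\gamma=1$. This proves the assertions about the manifold structure and loops.

For a point $p$, reverse the sign of the form on the two negative subspaces used above. This gives a Euclidean norm on $U\otimes_{\mathbb Z}\mathbb R$, for which the covolume of $U$ depends only on $r$. The marked vectors have norm $O(s^{-2})$. A nonzero $u\in U$ either pairs nontrivially with a marked vector, or lies in $V$ and has $Q(u)\ne0$. A nonzero element of $\mathcal O$ has absolute value at least $1$ at one of the two places. So in both cases $\|u\|\ge cs^2$.

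By Minkowski's second theorem, $U$ has a $\mathbb Z$-basis that, together with its dual basis, has norms at most $s^{-C}$. In this basis the trace form, multiplication by $\sqrt3$, and the marked vectors are given by integers of size at most $s^{-C}$. The coordinates of $p$ obey the same bound.

There are at most $s^{-C}$ possibilities for these integers. For each of them, any two such points satisfy $|\langle p,p'\rangle|\le s^{-C}$. So $Y_I$ is covered by $s^{-C}$ closed balls of radius $C\log(1/s)$. This gives compactness and the volume bound.

If $I=\emptyset$, then $u_0=(x,y)$, where $xy$ is a power of the prime $\sqrt3$ and $x,y$ are not both divisible by it. So $u_0$ is equivalent to $(1,\ell\sqrt3)$. The positive sheet of the line $V$ is one point. ∎

### 3.2. Walls.

A *wall vector of type $i\in I$* is a vector $z\in U$ with
$$Q(z)=0,\qquad\langle z,u_0\rangle=0,\qquad\langle z,u_j\rangle=\delta_{ij}\quad(j\in I).$$
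Let $v$ be its component in $V$, and put $\Gamma=(2\ell G)^{-1}$. For wall vectors of types $i$ and $j$ we have
$$\langle v_i,v_j\rangle=\langle z_i,z_j\rangle+\Gamma_{ij},\qquad\|\Gamma\|\le1/2\ell.\tag{3.2.1}$$
In particular $\langle v_i,v_i\rangle=\Gamma_{ii}>0$. Say that $z$ is *near* $p$ if $|\langle z,p\rangle|\le1$.

**Lemma 3.2.2.** *The wall vectors near $p$ are mutually orthogonal, and there is at most one of each type.*

**Proof.** For two such vectors $|\langle v_i,v_j\rangle|\le3$, so $|\langle z_i,z_j\rangle|\le4$. Since the conjugate of $V$ is definite, (3.2.1) gives $|\langle z_i,z_j\rangle^*|\le1/\ell$. Hence $\langle z_i,z_j\rangle=0$. If the types agree, the difference of the two vectors is an isotropic vector of $V\cap U$, and so is zero. ∎

Thus the equations $\langle z,p\rangle=0$, for $z$ of type $i$, define an embedded, co-oriented, totally geodesic *wall* in $Y_I$. The walls meet transversally, and their normals have Gram matrix $\Gamma$.

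Let $I'\subset I$, and let $z_i$ ($i\in I\setminus I'$) be mutually orthogonal wall vectors. The vectors $z_i,u_i$ ($i\in I\setminus I'$) span a split summand. Its complement $U'$ is split, by Witt cancellation and the first fact in 3.1. The vectors
$$u_j'=u_j-\sum_{i\in I\setminus I'}\langle u_j,u_i\rangle z_i,\qquad j\in I'\cup\{0\},$$
lie in $U'$, have the same inner products as the $u_j$, and are congruent to them modulo $\ell$. So $U'$ is a marked lattice of type $I'$, which we call the *restriction*. We have an orthogonal decomposition
$$V=V'\oplus\operatorname{span}(v_i:i\in I\setminus I').\tag{3.2.3}$$

Conversely, given $U'$, adjoin an orthogonal summand with basis $z_i,u_i$ and the prescribed inner products, and solve the formula above for the $u_j$. This *extension* is inverse to restriction, and both operations are transitive.

Positive sheets correspond under extension: adding the $z_i$ to a Lagrangian of $U'$ does not change $D_1$ or $D_2$. Adding one index $i$ multiplies the chosen generator of the top exterior power by $u_i\wedge z_i$. So, up to a sign depending only on $|I|$, the orientation of $V$ is that of $V'$ followed by $v_i$.

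Finally, let $p\in V'$ lie on the positive sheet. By Lemma 3.2.2, a wall vector of type $j\in I'$ near $p$ lies in $U'$, and it is a wall vector there. Conversely, wall vectors of $U'$ are wall vectors of $U$. We have shown:

**(3.2.4)** *Extension identifies $Y_{I'}$ isometrically with the intersection in $Y_I$ of the walls of types $I\setminus I'$. These identifications are transitive, and they preserve the wall vectors near each point.*

### 3.3. Gluing.

Cut $Y_I$ along all its walls, obtaining a compact hyperbolic manifold with corners $X_I$. Define $F:X_I\to[0,1]^I$ as follows. If no wall vector of type $i$ is near $p$, put $x_i=1/2$. Otherwise let $\xi_i=\langle z_i,p\rangle$, and put
$$x_i=\phi(\xi_i)\ \text{ on the side }\xi_i\ge0,\qquad x_i=1-\phi(-\xi_i)\ \text{ on the side }\xi_i\le0,$$
where
$$\phi(\xi)=\frac{\operatorname{arsinh}(\sqrt\ell\,\xi)}{2\operatorname{arsinh}\sqrt\ell}.$$
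We have $|d\xi_i|^2=\Gamma_{ii}+\xi_i^2\le1/\ell+\xi_i^2$. So for large $\ell$ each $x_i$ is $10^{-3}$-Lipschitz.

By (3.2.4), the preimage of a face of the cube of type $I'$ is a copy of $X_{I'}$, and $F$ restricts to its own map $F$. We may therefore take a copy $X_\sigma$ of $X_{I(\sigma)}$ for every cube $\sigma$ of $K$ and glue them in the pattern of $K$.

The preimage of each vertex is one point, and the preimage of each edge contains an arc joining its two ends. So all the vertices lie in one component, which we call $N$. We obtain a map $F:N\to K$.

The normal cone of $X_{\sigma_0}$ in $X_\sigma$ is canonically a linear copy of that of $\sigma_0$ in $\sigma$. Hence $N$ is a closed topological $n$-manifold.

**Lemma 3.3.1.** *We have $F^*w_1(K)=w_1(N)$, and $F$ has degree one with coefficients in the orientation systems.*

**Proof.** An ordering of $I$ orients both $X_I$ and $[0,1]^I$. By 3.2 these orientations pass to facets by the same rule, up to a sign depending only on the dimension. This gives the first claim.

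Take a point of an $n$-cube with all coordinates in $(0,1/2)$. A preimage has nearby wall vectors of all types, and these restrict to the unique marked lattice of type $\emptyset$. The preimage is then determined by the numbers $\xi_i$. So there is exactly one preimage, and $F$ is a local homeomorphism there. ∎

## Section 4. Smoothing.

### 4.1. A flat bundle.

Over $X_I$ consider the flat bundle
$$\mathcal W=V\oplus E_I^\perp,$$
where $V$ is tautological and $E_I^\perp\subset\mathbb E$ is constant. It carries a parallel form of signature $(m+1,2)$.

Let $e_i^\vee$ be the basis of $E_I$ dual to the $e_i$. By (3.2.1), orthogonal wall vectors $z_i$ give vectors $v_i$ with the same Gram matrix as the vectors $\frac{s^2}{2\sqrt\ell}e_i^\vee$. For $I'\subset I$, the $e_i^\vee$ with $i\in I\setminus I'$ span $E_I\cap E_{I'}^\perp$. Identifying these two families, we obtain from (3.2.3) a flat isometry
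$$V\oplus E_I^\perp\cong V'\oplus E_{I'}^\perp .\tag{4.1.1}$$
These isometries are transitive, since on both sides the vectors for a smaller type are orthogonal projections of those for a larger type.

So $\mathcal W$ is a flat bundle over $N$. It has the continuous section $\Phi(p)=p$, which takes values in the anti-de Sitter quadric $\langle w,w\rangle=-1$.

For a cube $\sigma_0$, let $B(\sigma_0)\subset K$ be the set of points in cubes $\sigma\supset\sigma_0$ whose coordinates of types in $I(\sigma_0)$ lie in $(0,1)$, and whose other coordinates differ from those of $\sigma_0$ by less than $1/2$.

Over $F^{-1}B(\sigma_0)$, each point has nearby wall vectors of all these other types. So (4.1.1) gives a parallel splitting $\mathcal W=V_0\oplus E_0^\perp$, in which
$$\Phi(p)=p_0+w,\qquad w\in\operatorname{Fan}(\sigma_0).\tag{4.1.2}$$
The coordinates of $w$ in its cone are a fixed multiple of the numbers $|\xi_i|$. The bundle $V_0$ is pulled back from $Y_{I(\sigma_0)}$ by normalizing $p_0$. This map is $1$-Lipschitz, being a nearest point projection on each piece. Near an interior point of $X_{\sigma_0}$, the section $\Phi$ identifies $N$ with an open subset of the intersection of the quadric with $V_0\oplus\operatorname{Fan}(\sigma_0)$.

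For an $n$-cube $\sigma$ and $p\in X_\sigma$, write $V_\sigma\subset\mathcal W_p$ for the summand $V$. Put $\tau_\sigma=\tau_{y(\sigma)}$, which lies in $E_{I(\sigma)}^\perp$ by Lemma 2.1.1(b). Reversing the sign of the form on $p$ and $\tau_\sigma$ gives a Euclidean norm on $\mathcal W_p$.

If $p$ also lies in $X_{\sigma'}$, decompose $\mathcal W_p=V_0\oplus E_0^\perp$ along a common face containing $F(p)$. Lemma 2.1.1(a), (c) then gives:

**(4.1.3)** *At a common point of $X_\sigma$ and $X_{\sigma'}$, the pairs $(V_\sigma,\tau_\sigma)$ and $(V_{\sigma'},\tau_{\sigma'})$ are $O(\delta)$-close in this norm.*

### 4.2. Charts of uniform size.

Fix $p\in X_\sigma$, with $\sigma$ an $n$-cube. Let $B_R$ be the ball of radius $R$ about $p$ in the hyperboloid of $V_\sigma$. By *Lipschitz norm* we mean the supremum plus the Lipschitz constant.

**Proposition 4.2.1.** *There is an open embedding $\chi:B_{20}\to N$ with $\chi(p)=p$ such that, in the flat trivialization along $\chi$, the map $q\mapsto\Phi(\chi(q))-q$ has Lipschitz norm $O(\delta)$. For every piece $X_{\sigma'}$ of dimension $n$ met by $\chi$, the pair $(V_{\sigma'},\tau_{\sigma'})$ is $O(\delta)$-close to $(V_\sigma,\tau_\sigma)$.*

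**Proof.** Call a path from $p$ *short* if it has length at most $50$ and consists of at most $C_0$ geodesic segments, each lying in one $n$-dimensional piece. Along a short path the norms stay uniformly comparable. So by (4.1.3), the pair $(V,\tau)$ stays $O(\delta)$-close to its initial value.

Let $\Pi$ be the map obtained by developing $\Phi$, projecting to $V_\sigma$, and normalizing to the hyperboloid. By (2.3.1) and (4.1.2), near the end of a short path the cone over the image of $\Phi$ is an $O(\delta)$-Lipschitz graph over the current space $V$. It is therefore also a graph over $V_\sigma$. So $\Pi$ is a local homeomorphism there. On each piece it sends geodesics to geodesics and distorts lengths by a factor $1+O(\delta)$.

Let $\sigma_0$ be the face of $\sigma$ obtained by rounding to $0$ or $1$ those coordinates of $F(p)$ that lie outside $[1/4,3/4]$. Since the coordinates are $10^{-3}$-Lipschitz, every path from $p$ of length at most $50$ stays in $F^{-1}B(\sigma_0)$.

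Now lift a geodesic ray of length at most $20$ from $p$ through $\Pi$, continuing in each piece for as long as possible. In the splitting (4.1.2), each piece lies in a fixed convex cone, and the lift leaves the piece only when it leaves this cone. The projection of the cone to $V_\sigma$ is convex, so the ray never returns to it. Thus no piece is used twice. There are at most $C_0$ pieces over $B(\sigma_0)$, so the lift remains short and exists along the whole ray.

By monodromy, the lifted rays define a continuous local inverse $\chi$ of $\Pi$ on $B_{20}$. On each piece, $\Phi(\chi(q))$ is the normalization of $q+\zeta(q)$, where $\zeta:V_\sigma\to V_\sigma^\perp$ is linear of norm $O(\delta)$. This gives the Lipschitz estimate.

Finally, suppose $\chi(q)=\chi(q')$. The two lifted rays form a loop of length less than $50$. Its projection to $Y_{I(\sigma_0)}$ is null-homotopic by Lemma 3.1.1, so its holonomy in $\mathcal W$ is trivial. Hence $q=q'$. ∎

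### 4.3. Flattening.

**Proposition 4.3.1.** *There are a smooth structure on $N$ and a smooth section $\Phi'$ of the quadric bundle, differing from $\Phi$ by $O(\delta)$ in Lipschitz norm, that is locally a spacelike immersion. The induced metric has sectional curvatures $-1+O(\delta^2)$, and its volume is at most twice the total volume of the pieces.*

**Proof.** Take a maximal $1$-separated subset of $N$, with charts $\chi_j$ from Proposition 4.2.1. The sets $\chi_j(B_2)$ cover $N$. By volume comparison, each $\chi_j(B_5)$ meets at most $C$ of the others. Color the charts with $C$ colors so that these sets are disjoint within each color.

By Proposition 4.2.1, the trivializations of two overlapping charts differ by a bounded element of $O(n,1)\times O(m+1-n)$ composed with an element $1+O(\delta)$. So, up to a constant factor, the property of being a graph with Lipschitz norm $O(\delta)$ does not depend on the chart. The same holds for being a smooth graph with $C^2$-norm $O(\delta)$.

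We modify the section one color at a time, keeping it within $O(\delta)$ of $\Phi$ in Lipschitz norm. In a chart of the current color, its image over $B_{10}$ is the normalization of a graph $q+\zeta(q)$, where $\zeta$ takes values in $V_\sigma^\perp$ and has Lipschitz norm $O(\delta)$. Replace $\zeta$ by $(1-\beta)\zeta$, where $\beta$ is a fixed cutoff equal to $1$ on $B_3$ and supported in $B_4$.

This changes the section by $O(\delta)$ in Lipschitz norm and makes its image totally geodesic near $\chi_j(B_2)$. Wherever the image was already a smooth graph with $C^2$-norm $O(\delta)$, it remains one, with a larger constant.

After $C$ rounds, the image is everywhere locally a smooth graph with $C^2$-norm $O(\delta)$. These graphs give $N$ a smooth structure and a Riemannian metric. The quadric has constant curvature $-1$, and the second fundamental form is $O(\delta)$. So the Gauss equation gives the curvature bound. The volume bound follows from the Lipschitz estimate. ∎

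## Section 5. Proof of the Main Theorem.

Give $N$ the metric of Proposition 4.3.1, rescaled by a factor $1+O(\delta^2)$ so that it is $C\delta^2$-pinched. There are at most $C_Ms^{-3n}$ pieces of dimension $n$, each of volume at most $s^{-C}$. Hence
$$\operatorname{vol}(N)\le C_Ms^{-C}.$$
Given $\epsilon$, take the largest admissible $s$ with $Cs^{2\kappa}\le\epsilon$. This proves items 1 and 5, with $\alpha$ depending only on $n$.

Put $f=\psi\circ F$. By Lemma 3.3.1 and 2.3, $f^*w_1(M)=w_1(N)$, and $f$ carries the twisted fundamental class of $N$ to that of $M$. Therefore
$$f_*(f^*a\cap[N])=a\cap[M]$$
for cohomology classes $a$ with any local coefficients. Poincaré duality gives items 2 and 3.

For item 4, let $\nu$ be the orthogonal complement of $\mathbb R\Phi'\oplus d\Phi'(TN)$ in $\mathcal W$. Over $X_\sigma$ it is $O(\delta)$-close to $E_{I(\sigma)}^\perp$. Let $\mathcal N\to M$ be the bundle with fibers $T_x^\perp\subset\mathbb E$. It is the normal bundle of $M$ in $\mathbb R^m$ plus a trivial plane bundle.

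For $p\in X_\sigma$, the point $f(p)$ is within $8s$ of $y(\sigma)$. By Lemma 2.1.1, the orthogonal projection
$$\mathcal N_{f(p)}\longrightarrow E_{I(\sigma)}^\perp\subset\mathcal W_p$$
is within $O(\delta)$ of an isometry. At a common point of two pieces, the two projections take values in the same subspace $E_0^\perp$ and differ by $O(\delta)$. Extend each projection to a small neighborhood of its piece, combine them with a partition of unity, and project to $\nu$. This gives an isomorphism $f^*\mathcal N\cong\nu$.

Thus $\mathcal W\cong\mathbb R\oplus TN\oplus f^*\mathcal N$, and so
$$TN\oplus\mathbb R^{m+3}\cong f^*TM\oplus\mathcal W .$$
The bundle $\mathcal W$ is flat, so its rational Pontryagin classes vanish. This proves item 4. Replacing $f$ by a homotopic smooth map completes the proof. ∎

**Proof of the Addendum.** For any Riemannian manifold $N$, give $TN\oplus\mathbb R$ the connection
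$$D_X(Y,t)=\big(\nabla_XY+tX,\ Xt+\langle X,Y\rangle\big).$$
Its curvature is the difference between the curvature tensor of $N$ and that of constant curvature $-1$. If $N$ is $\epsilon$-pinched, this difference is $O(\epsilon)$. By Chern–Weil theory every Pontryagin number of $N$ is then at most $C\epsilon^{n/2}\operatorname{vol}(N)$ in absolute value. By items 3 and 4, one of these numbers is a nonzero integer. ∎
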